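# Sharp Gaussian approximation for real stable generating functions in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X\in\mathbb Z_{\ge0}^d$ have a real stable probability generating polynomial, mean $\mu$ and covariance $\Sigma$. We prove three estimates with absolute constants. First, $X$ can be coupled to $N(\mu,\Sigma)$ with mean square error $O(d)$. Second, its relative entropy with respect to the rounded Gaussian is $O(\operatorname{tr}\Sigma^{-1})$. Third, if $\mu$ is a lattice point, then $\mathbb P(X=\mu)=\det(2\pi\Sigma)^{-1/2}e^{O(\operatorname{tr}\Sigma^{-1})}$. All three are optimal up to the constants.

## 1. Introduction

A finitely supported random vector $X\in\mathbb Z_{\ge0}^d$ is *strongly Rayleigh* (SR) if $\mathbb E\prod_j z_j^{X_j}$ is *stable*, that is, nonzero whenever all $\operatorname{Im}z_j>0$. Examples include the counts in disjoint sets of a finite Hermitian determinantal process or of a random spanning tree [BBL]. Another example is a *Poisson multinomial* vector: a sum of independent vectors with values in $\{0,e_1,\dots,e_d\}$.

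For $d=1$, an SR variable is a sum of independent Bernoulli variables, so central and local limit theorems hold with sharp rates. For $d\ge2$ the polynomial need not factor. We show that the zeros nevertheless force sharp limit theorems, uniformly in $d$.

### Previous results

Let $\sigma_{\max}^2$ and $\sigma_{\min}^2$ be the extreme eigenvalues of $\Sigma$, and let $n$ bound the degree.

**General SR laws.** For fixed $d$, Ghosh, Liggett and Pemantle [GLP] proved a central limit theorem when $\sigma_{\max}\gg n^{1/3}$. They asked for the best quantitative version (their Question 2). Michelen and Sahasrabudhe weakened the hypothesis to $\sigma_{\max}>n^\varepsilon$ [MS1], and then to $\sigma_{\max}\to\infty$ [MS2]. These multivariate theorems use the Cramér–Wold device and give weak convergence in fixed dimension, with no rate. A quantitative version is announced in [MS2]; I am not aware that it has appeared.

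**Poisson multinomial laws.** Valiant and Valiant [VV] bounded the total variation distance to a discretized Gaussian by $O(d^{4/3}\sigma_{\min}^{-1/3}\log^{2/3}n)$. Daskalakis, De, Kamath and Tzamos [DDKT] and Diakonikolas, Kane and Stewart [DKS] removed the dependence on $n$. The bound of [DKS] is polynomial in $d$ and optimal in $\sigma_{\min}$ up to logarithms.

**Coefficients.** Gurvits's method [G] bounds coefficients of stable polynomials from below using their capacity. Gaussian asymptotic formulas in growing dimension are known for particular families under regularity or expansion hypotheses, for example [BH, IMZ1].

### New results

Throughout, $C,c>0$ and all implied constants are absolute. In Theorems 1–3, $X\in\mathbb Z^d_{\ge0}$ is SR with mean $\mu$ and covariance $\Sigma$, and $Z\sim N(\mu,\Sigma)$.

**Theorem 1 (coupling).** There is a coupling with $\mathbb E|X-Z|^2\le Cd$.

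There is no hypothesis on $\Sigma$. Dividing by $\sigma_{\max}$ gives the multivariate theorem of [MS2] with the optimal Wasserstein rate $\sqrt d/\sigma_{\max}$.

**Theorem 2 (relative entropy and total variation).** Suppose $\Sigma\succ0$, and let $[Z]$ be the lattice point nearest to $Z$. Then
$$D_{\rm KL}(X\,\|\,[Z])\le C\operatorname{tr}\Sigma^{-1},\qquad d_{\rm TV}(X,[Z])\le C\sqrt{\operatorname{tr}\Sigma^{-1}}\le \frac{C\sqrt d}{\sigma_{\min}}.$$

This improves the bounds above even for Poisson multinomial laws, and it is optimal within that class.

**Theorem 3 (local limit theorem).**

(a) If $\Sigma\succ0$, then $\max_x\mathbb P(X=x)\le\det(2\pi\Sigma)^{-1/2}\exp\big(C\operatorname{tr}(I+\Sigma)^{-1}\big)$.

(b) If $\mu\in\mathbb Z^d$, then $\mathbb P(X=\mu)\ge\det\big(2\pi(\Sigma+CI)\big)^{-1/2}$.

By tilting, Theorem 3 applies to every interior coefficient. Let $p$ be stable with nonnegative coefficients, and let $\alpha$ be a lattice point interior to its Newton polytope. (If $p$ is homogeneous, first set one variable to $1$.) Let $\Sigma_\alpha$ be the Hessian of $\log p(e^\theta)-\alpha\cdot\theta$ at its minimum. Then
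$$[z^\alpha]\,p=\Big(\inf_{z>0}\frac{p(z)}{z^\alpha}\Big)\,\frac{e^{O(\operatorname{tr}\Sigma_\alpha^{-1})}}{\sqrt{\det(2\pi\Sigma_\alpha)}}.$$
The infimum is Gurvits's capacity. This is an asymptotic formula whenever $\operatorname{tr}\Sigma_\alpha^{-1}\to0$, however $d$ grows.

The method also gives an application to counting. Let $\mathrm{EO}$ be the number of Eulerian orientations of a graph with degrees $d_v$, and let $\mathrm{Pa}=\prod_v2^{-d_v/2}\binom{d_v}{d_v/2}$ be Pauling's estimate for it.

**Corollary 4.** Every simple graph with positive even degrees satisfies
$$0\le\log\frac{\mathrm{EO}}{\mathrm{Pa}}\le C\sum_v\frac{\log d_v}{d_v}.$$

The lower bound is due to Lieb and Wu and to Schrijver [S]. The upper bound proves Conjecture 2.2 of Isaev, McKay and Zhang [IMZ2]: the error per vertex tends to zero when the harmonic mean degree tends to infinity. Partial results appear in [IMZ2, HIMZ], and a solution of the regular case is reported in [L].

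### Method

The main new tool is an inequality for third cumulants (Lemma 6). It shows that conditioning on one coordinate changes $\Sigma$ almost exactly as it would for a Gaussian (Lemma 7). We then reveal the coordinates in an adaptive order that makes the errors summable.

Revealing one coordinate at a time follows Gurvits [G] and Pemantle–Peres [PP]. The martingale coupling in Section 5 is in the spirit of Eldan–Mikulincer–Zhai [EMZ].

## 2. Preliminaries

### Matrices

Write $A[v]=v^{\mathsf T}Av$, and let $\|\cdot\|_1$ be the trace norm. If $\pm F\preceq P$, then $F=P^{1/2}JP^{1/2}$ for a symmetric $J$ with $\|J\|\le1$. Hence, for $G\succeq0$,
$$|u^{\mathsf T}Fv|^2\le P[u]P[v],\qquad \|F\|_1\le\operatorname{tr}P,\qquad FGF\preceq\|P^{1/2}GP^{1/2}\|\,P.\tag{1}$$
We use the following norm on symmetric matrices:
$$\|F\|_\diamond=\min\{\operatorname{tr}D: D\text{ diagonal},\ \pm F\preceq D\}\ \ge\ \|F\|_1 .$$
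By Cauchy–Schwarz, $\|rr^{\mathsf T}\|_\diamond\le|r|_1^2$, where $|r|_1$ is the $\ell^1$ norm.

### Stable polynomials

A subscript $\theta$ refers to the law tilted by $e^{\theta\cdot X}$. We use three known facts.

**(F1)** Stability is preserved by positive scaling of variables, differentiation, real specialization and the inversion $p\mapsto z_i^{\deg_ip}p(\dots,-1/z_i,\dots)$, unless the result is zero [W]. For nonnegative coefficients it is also preserved by homogenization [BBL, Theorem 4.5].

Consequently, SR laws are closed under tilting and under conditioning on $X_i=k$. They are also closed under conditioning on $X_i\in\{k,k+1\}$: differentiate, invert, differentiate, invert and rescale. Each coordinate has a real-rooted generating function, so it is distributed as a sum of independent Bernoulli variables.

**(F2)** The support of a homogeneous stable polynomial is M-convex [B]. Hence the support of an SR law contains every lattice point of its convex hull.

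**(F3)** (Helton–Vinnikov [HV], in the form of [LPR].) Let $P(x,y,s)$ be a real homogeneous polynomial with $P(1,0,0)=1$ that is real-rooted in $x$ for all real $y,s$. Then $P=\det(xI+yA+sR)$ for some real symmetric matrices $A,R$.

### Bernoulli sums

Let $S$ be a sum of independent Bernoulli variables with mean $m$, variance $V$ and cumulants $\kappa_j$. Bernstein's inequality gives
$$\mathbb P(|S-m|\ge y)\le2e^{-y^2/(2V+y)}.\tag{2}$$
The bounds $|\kappa_3|,|\kappa_4|\le V$ hold under every tilt, so $e^{-|t|}V\le V_t\le e^{|t|}V$. Therefore
$$|y|\le V/2\quad\Longrightarrow\quad \mathbb E_tS=m+y\ \text{ for some }|t|\le2|y|/V.\tag{3}$$
Put $\phi(t)=\mathbb Ee^{t(S-m)}$. Estimating each Bernoulli factor gives
$$|\phi(s+\mathrm i\tau)|\le\exp\big(\tfrac e2Vs^2-2e^{-|s|}V\sin^2(\tau/2)\big)\qquad(|s|\le1).\tag{4}$$
Taylor expansion of the logarithm of each factor gives, for $|\tau|\le\pi/2$,
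$$\phi(\mathrm i\tau)=e^{-V\tau^2/2}\big(1-\mathrm i\kappa_3\tau^3/6\big)+O\big((V\tau^4+V^2\tau^6)e^{-cV\tau^2}\big).\tag{5}$$

From now on $V_0$ is a sufficiently large absolute constant, and $H$ denotes Shannon entropy.

**Lemma 5.** Let $V\ge V_0$, $k\in\mathbb Z$ and $y=k-m$, with $|y|\le V/2$. Then
$$-\log\mathbb P(S=k)=\tfrac12\log(2\pi V)+\frac{y^2}{2V}+\frac{\kappa_3y}{2V^2}-\frac{\kappa_3y^3}{6V^3}+O\Big(\frac1V+\frac{y^4}{V^3}\Big).\tag{6}$$
For $V\ge V_0$ we also have $H(S)\ge\frac12\log(2\pi eV)-C/V$. For every $V$, there is a coupling with $g\sim N(0,V)$ such that $\mathbb E(S-m-g)^2\le C$.

*Proof.* For $y=0$, (6) follows from (4), (5) and Fourier inversion.

In general take $t=t(y)$ from (3). Then $\mathbb P(S=k)=e^{-\mathcal I(y)}\mathbb P_t(S=k)$, where $\mathcal I(0)=0$, $\mathcal I'=t$ and $t'=1/V_t$. So the left side of (6) equals $\mathcal I(y)+\frac12\log(2\pi V_t)+O(1/V)$. Differentiating in $y$ gives
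$$\mathcal I'''=-\kappa_{3,t}/V_t^3,\quad \mathcal I''''=O(V^{-3}),\quad(\log V_t)'=\kappa_{3,t}/V_t^2,\quad(\log V_t)''=O(V^{-2}).$$
Taylor's theorem now gives (6). Averaging (6) over $k$, and using (2) for the tails, gives the entropy bound.

Let $U$ be independent and uniform on $[-\frac12,\frac12]$. Then
$$D_{\rm KL}(S+U\,\|\,N(m,V))=\tfrac12\log(2\pi eV)+\tfrac1{24V}-H(S)\le C/V.$$
Talagrand's inequality $W_2^2\le2VD_{\rm KL}$ [T] gives the coupling. For $V<V_0$, use the independent coupling. ∎

## 3. The third cumulant inequality

Adjoin the coordinate $X_0=n-\sum_{j\ge1}X_j$. By (F1), the generating polynomial $p(z_0,\dots,z_d)$ is homogeneous and stable. For distinct $i,j\in\{0,\dots,d\}$ and $v\in\mathbb R^{d+1}$, set
$$w_{ij}=-\operatorname{Cov}(X_i,X_j),\qquad M_i[v]=\sum_{j\ne i}w_{ij}(v_j-v_i)^2.$$
Since $\sum_{j\ge0}X_j$ is constant, $\operatorname{Var}X_i=\sum_{j\ne i}w_{ij}$ and $\operatorname{Var}(v\cdot X)=\sum_{i<j}w_{ij}(v_i-v_j)^2$.

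Let $\kappa(u,v,h)$ be the joint cumulant of $u\cdot X$, $v\cdot X$ and $h\cdot X$. It is the derivative of $\operatorname{Cov}(u\cdot X,v\cdot X)$ under tilting in direction $h$. Adding a constant vector to an argument changes neither $\kappa$ nor $M_i$.

**Lemma 6.** All $w_{ij}$ are nonnegative, and for all $i\in\{0,\dots,d\}$ and $u,v\in\mathbb R^{d+1}$,
$$|\kappa(e_i,u,v)|\le\sqrt{M_i[u]\,M_i[v]}.\tag{7}$$
Suppose further that $v_i=0$. Put $V=\operatorname{Var}X_i$, $f(t)=\mathbb E_{te_i}(v\cdot X)$ and $q(t)=\operatorname{Var}_{te_i}(v\cdot X)$; the last two are rational functions of $e^t$. With $\gamma(t)=|\cos(\operatorname{Im}t/2)|^{-1}$, we have for $|\operatorname{Re}t|\le1$
$$|f'(t)|\le C\gamma^3\sqrt{VM_i[v]},\qquad|q'(t)|\le C\gamma^3M_i[v].\tag{8}$$

The nonnegativity of $w_{ij}$ is well known [BBL, GLP].

*Proof.* We may assume $v_i=0$ throughout. By (F3),
$$p(x\mathbf 1+ye_i+sv)=\det(xI+yA+sR),$$
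and we may take $A=\operatorname{diag}(a_r)$. Let $z=e^t$ and $\ell_r=1+(z-1)a_r$. The product $\prod_r\ell_r=\mathbb Ez^{X_i}$ has no positive zero, so $a_r\in[0,1]$. Hence $|\ell_r|\ge1/(e\gamma)$ for $|\operatorname{Re}t|\le1$.

First take $v=e_j$. Then $R\succeq0$, because $\det(xI+R)>0$ for $x>0$. The tilted mean of $X_j$ is $m_j(z)=\sum_rR_{rr}/\ell_r$. Therefore
$$w_{ij}=-m_j'(1)=\sum_rR_{rr}a_r\ge0,\qquad|m_j'(z)|\le C\gamma^2w_{ij}.$$
For general $v$ we have $f=\sum_jv_jm_j$ and $\sum_j|v_j|w_{ij}\le\sqrt{VM_i[v]}$. This proves the first bound in (8).

Next use $e^{sv_j}=1+sv_j+s^2v_j^2/2+O(s^3)$ and differentiate $\log p$ twice in $s$. This gives
$$q=\sum_{j\ne i}v_j^2m_j(z)-\beta(z),\qquad\beta(z)=\sum_{r,r'}\frac{R_{rr'}^2}{\ell_r\ell_{r'}}.$$
Consequently
$$\kappa(e_i,v,v)=q'(0)=-M_i[v]+\sum_{r,r'}R_{rr'}^2(a_r+a_{r'})\ \ge\ -M_i[v].$$
The reflected vector $(n-X_j)_{j=0}^d$ has the homogeneous stable generating polynomial $p(1/z_0,\dots,1/z_d)\prod_jz_j^n$. It has the same weights $w_{ij}$ and the opposite third cumulants. Hence $|\kappa(e_i,v,v)|\le M_i[v]$, and (1) gives (7).

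It also follows that $\sum R_{rr'}^2(a_r+a_{r'})\le2M_i[v]$. So $|\beta'(z)|\le C\gamma^3M_i[v]$, which gives the second bound in (8). ∎

We extend vectors in $\mathbb R^d$ by $v_0=0$, so that each $M_i$ is also a $d\times d$ matrix. Then
$$0\preceq M_i\preceq\Sigma,\qquad\sum_{i=1}^dM_i\preceq2\Sigma.\tag{9}$$

## 4. Conditioning on one coordinate

Fix $i\in\{1,\dots,d\}$, and let $S=X_i$ have mean $m$ and variance $V$. Define
$$b=\Sigma e_i/V,\qquad\Sigma^\circ=\Sigma-Vbb^{\mathsf T},\qquad B[v]=\min_{v_i}M_i[v]/V,$$
with $b=0$ and $B=0$ if $V=0$. Note that $\sum_{j\ne i}|b_j|\le1$.

The minimum defining $B$ is attained at $v_i=\sum_jw_{ij}v_j/V$. This choice makes $v\cdot X$ uncorrelated with $S$, so that $\Sigma[v]=\Sigma^\circ[v]$. Comparing also with the choice $v_i=0$, we get
$$VB\preceq\Sigma^\circ,\qquad VB\preceq M_i,\qquad\|B\|_\diamond\le1.\tag{10}$$

For $k$ in the support of $S$, put $y=k-m$. The errors in the Gaussian conditioning formulas are
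$$r_k=\mathbb E[X\mid S=k]-\mu-yb,\qquad\Delta_k=\operatorname{Cov}(X\mid S=k)-\Sigma^\circ.$$
By the law of total covariance,
$$N:=\mathbb E\,r_Sr_S^{\mathsf T}=-\mathbb E\Delta_S.$$
The matrices $\Sigma^\circ,B,\Delta_k,N$ vanish in row and column $i$, and $(r_k)_i=0$.

**Lemma 7.**

(a) $\|\Delta_k\|_\diamond\le|y|+\sqrt V+V$ and $|r_k|_1\le2|y|+\sqrt V$.

(b) $N\preceq M_i$ and $\mathbb E(\Delta_S+N)^2\preceq2M_i$.

(c) If $V\ge V_0$ and $|y|\le V/2$, then
$$\pm\Delta_k\preceq C(1+|y|)B,\qquad r_kr_k^{\mathsf T}\preceq C(1+y^4/V^2)B.$$

*Proof of (a) and (b).* The support of $S$ is an interval. Condition on $S\in\{k,k+1\}$, and tilt so that both values have probability $\frac12$. Under this SR law,
$$4w_{ij}=\mathbb E[X_j\mid k]-\mathbb E[X_j\mid k+1],$$
$$4\kappa(e_i,v,v)=\operatorname{Var}(v\cdot X\mid k+1)-\operatorname{Var}(v\cdot X\mid k).$$
Apply Lemma 6 and sum over consecutive values. For $k<k'$, the numbers $\pi_j=\mathbb E[X_j\mid k]-\mathbb E[X_j\mid k']$, for $j\in\{0,\dots,d\}\setminus\{i\}$, are nonnegative and sum to $k'-k$. Moreover
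$$\pm\big(\operatorname{Cov}(X\mid k')-\operatorname{Cov}(X\mid k)\big)\preceq\mathcal L_{kk'},\qquad\mathcal L_{kk'}[v]:=\sum_{j\ne i}\pi_j(v_j-v_i)^2.\tag{11}$$
Set $\mathcal L_{k'k}=\mathcal L_{kk'}$, and note that $\|\mathcal L_{kk'}\|\le2|k-k'|$.

Return to the original law, and let $S'$ be an independent copy of $S$. Writing each covariance $w_{ij}$ in terms of two independent copies gives
$$\mathbb E\big[|S-S'|\,\mathcal L_{SS'}\big]=2M_i.$$
By Cauchy–Schwarz, $(\mathbb E[v\cdot X\mid k]-\mathbb E[v\cdot X\mid k'])^2\le|k-k'|\,\mathcal L_{kk'}[v]$. Hence $N\preceq\operatorname{Cov}(\mathbb E[X\mid S])\preceq M_i$. By (1) and (11),
$$\mathbb E(\Delta_S+N)^2=\tfrac12\mathbb E(\Delta_S-\Delta_{S'})^2\preceq2M_i.$$
This proves (b).

Restricting to $v_i=0$ gives $\|\Delta_k-\Delta_{k'}\|_\diamond\le|k-k'|$ and $\|N\|_\diamond\le V$. Since $\Delta_k=\mathbb E(\Delta_k-\Delta_S)-N$ and $\mathbb E|k-S|\le|y|+\sqrt V$, the first bound in (a) follows. The second follows in the same way from $\sum_j\pi_j=k'-k$ and $\sum_{j\ne i}|b_j|\le1$.

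*Proof of (c).* Fix $v$, and choose $v_i$ so that $Y=v\cdot(X-\mu)$ is uncorrelated with $S$. Put $M=M_i[v]=VB[v]$. We must show
$$|\mathbb E[Y\mid k]|\le C\Big(1+\frac{y^2}V\Big)\sqrt{\frac MV},\qquad|\operatorname{Var}(Y\mid k)-\operatorname{Var}Y|\le C(1+|y|)\frac MV.\tag{12}$$

*Step 1: the case $y=0$.* Subtract a constant from all $d+1$ coordinates of $v$ to make $v_i=0$. Let $f(t)$ and $q(t)$ be the tilted mean and variance of $Y$. Then (8) applies, and $f(0)=f'(0)=0$. Consider the entire, $2\pi\mathrm i$-periodic functions
$$F_1=\phi f=\mathbb E\big[Ye^{t(S-k)}\big],\qquad F_2=\phi\,(q-q(0)+f^2)=\mathbb E\big[(Y^2-\mathbb EY^2)e^{t(S-k)}\big].$$
We integrate them over $t=\mathrm i\tau$, $-\pi/2\le\tau\le3\pi/2$.

For $|\tau|\le\pi/2$, (8) and Cauchy's estimate give
$$|f(\mathrm i\tau)|\le C\tau^2\sqrt{VM},\qquad q(\mathrm i\tau)-q(0)=\mathrm i\tau q'(0)+O(\tau^2M),\qquad|q'(0)|\le M.$$
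On this interval, (4) gives $\int|\tau|^j|\phi|=O(V^{-(j+1)/2})$ for $j\le4$, and (5) gives $\int\tau\phi=O(V^{-3/2})$. So the integrals of $F_1$ and $F_2$ over it are $O(\sqrt M/V)$ and $O(MV^{-3/2})$, respectively.

For $\pi/2\le\tau\le3\pi/2$, consider the circle of radius $1/10$ about $\mathrm i\tau$. On it, $|\phi|\le e^{-cV}$ by (4). Integrate (8) along segments from $0$ in the strip $|\operatorname{Im}t|<\pi$, and use periodicity. On the circle this gives
$$|F_1|\le C\gamma^3\sqrt{VM}\,e^{-cV},\qquad|F_2|\le C\gamma^6VMe^{-cV}.$$
The average of $\log\gamma$ over these circles is bounded, and $\log|F_j|$ is subharmonic. So the same bounds hold at the centre without the factors $\gamma$. This range of $\tau$ is therefore negligible.

Dividing the two integrals by $2\pi\,\mathbb P(S=k)\ge cV^{-1/2}$ proves (12) for $y=0$.

*Step 2: general $y$.* By (3), choose $|t|\le2|y|/V\le1$ with $\mathbb E_tS=k$, tilting in direction $e_i$. Along the tilt, (7) gives
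$$|w_{ij}'|=|\kappa(e_j,e_i,e_i)|\le M_j[e_i]=w_{ij}.$$
So $M_i[v]$ and $\operatorname{Var}S$ change by at most a factor $e$. Integrating (7) then gives
$$|\operatorname{Var}_tY-\operatorname{Var}Y|\le e|t|M,\qquad|\operatorname{Cov}_t(Y,S)|\le e|t|\sqrt{VM},\qquad|\mathbb E_tY|\le et^2\sqrt{VM}.$$
Apply Step 1 under $\mathbb P_t$ to $Y'=Y-S\operatorname{Cov}_t(Y,S)/V_t$, after centring it. Its coefficient of $X_i$ minimizes the tilted form $M_i$, so the value of that form is at most $eM$. Also $\operatorname{Var}_tY'=\operatorname{Var}_tY+O(t^2M)$. The tilt does not change the law given $S=k$, so
$$|\mathbb E[Y\mid k]-\mathbb E_tY|\le C\sqrt{M/V},\qquad|\operatorname{Var}(Y\mid k)-\operatorname{Var}_tY|\le C(M/V+t^2M).$$
Together these bounds give (12). ∎

## 5. Proof of Theorem 1

In the notation of Section 4, put $\mathcal R=N+\mathbb E[\Delta_S(\Sigma^\circ+I)^{-1}\Delta_S]$. We first show that
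$$\operatorname{tr}\mathcal R\le C,\qquad\mathcal R\preceq CM_i.\tag{13}$$
When Lemma 7(c) applies, (1) and (10) give
$$|r_k|^2+\operatorname{tr}\big(\Delta_k(\Sigma^\circ+I)^{-1}\Delta_k\big)\le C(1+y^4/V^2)+C(1+|y|)^2/V,$$
which has bounded expectation. In the other cases the left side is at most $|r_k|_1^2+\|\Delta_k\|_\diamond^2$, which contributes $O(1)$ by Lemma 7(a) and (2). This proves the trace bound. In particular $\|N\|\le C$, so Lemma 7(b) gives $\mathcal R\preceq N+N^2+\mathbb E(\Delta_S+N)^2\preceq CM_i$.

**The coupling.** Reveal the coordinates of $X$ one at a time. After $\ell$ steps, let $\mu_\ell$ and $\Sigma_\ell$ be the conditional mean and covariance, and put $A_\ell=\Sigma_\ell+I$. We construct adapted matrices $T_\ell$, starting from $T_0=I$, and set
$$\epsilon_\ell=\operatorname{tr}\big((T_\ell-I)A_\ell(T_\ell-I)^{\mathsf T}\big).$$

At step $\ell$, use the notation of Section 4 for the current conditional law, and write $T=T_\ell$. By (9), there is an unrevealed coordinate $i$ with
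$$\operatorname{tr}\big((T-I)M_i(T-I)^{\mathsf T}\big)\le\frac{2\epsilon_\ell}{d-\ell}.\tag{14}$$
Reveal $S=X_i$, and write $V_\ell,b_\ell$ for $V,b$. Using $S$ and fresh randomness, generate $g_\ell$ as in Lemma 5. Given the past, $g_\ell\sim N(0,V_\ell)$.

Put $\bar A=\Sigma^\circ+I$, so that $A_{\ell+1}=\bar A+\Delta_S$. Define
$$Q=(\bar A^{-1/2}A_{\ell+1}\bar A^{-1/2})^{1/2},\qquad T_{\ell+1}=T\bar A^{1/2}Q^{-1}\bar A^{-1/2}.$$
Then
$$T_{\ell+1}A_{\ell+1}T_{\ell+1}^{\mathsf T}=T\bar AT^{\mathsf T}=TA_\ell T^{\mathsf T}-V_\ell(Tb_\ell)(Tb_\ell)^{\mathsf T}.$$
Hence $\exp\big(\mathrm iu\cdot\sum_{j<\ell}T_jb_jg_j-\frac12(T_\ell A_\ell T_\ell^{\mathsf T})[u]\big)$ is a martingale for each $u\in\mathbb R^d$. Let $\xi\sim N(0,I)$ be independent of everything else. Since $A_d=I$, it follows that
$$Z'=\sum_{\ell<d}T_\ell b_\ell g_\ell+T_d\xi\ \sim\ N(0,\Sigma+I).$$

**The error.** Write
$$X-\mu+\xi-Z'=\sum_\ell(\mu_{\ell+1}-\mu_\ell-b_\ell g_\ell)-\Big(\sum_\ell(T_\ell-I)b_\ell g_\ell+(T_d-I)\xi\Big).$$
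The terms of the first sum are martingale differences of the form $(S-m-g_\ell)b_\ell+r_S$. By Lemma 5 and (13), this sum has second moment at most $Cd$. The expression in large parentheses has second moment $J_d$, where
$$J_\ell=\mathbb E\Big[\epsilon_\ell+\sum_{j<\ell}V_j|(T_j-I)b_j|^2\Big].$$

To bound the increments of $J_\ell$, put $R=\bar A^{1/2}(Q-I)^2\bar A^{1/2}$. Since $(Q-I)^2\preceq(Q^2-I)^2$, we have $0\preceq R\preceq\Delta_S\bar A^{-1}\Delta_S$. Also $T_{\ell+1}A_{\ell+1}=T(\bar A+\frac12\Delta_S-\frac12R)$. Expanding the traces gives
$$\epsilon_{\ell+1}+V_\ell|(T-I)b_\ell|^2-\epsilon_\ell=\operatorname{tr}\big((I-T)\Delta_S\big)+\operatorname{tr}(TR).$$
Given the past, the right side has expectation $\operatorname{tr}\mathbb ER+\operatorname{tr}((T-I)P)$, where $P=N+\mathbb ER$ satisfies $0\preceq P\preceq\mathcal R$. By Cauchy–Schwarz, (13) and (14),
$$|\operatorname{tr}((T-I)P)|^2\le\operatorname{tr}P\cdot\operatorname{tr}\big((T-I)P(T-I)^{\mathsf T}\big)\le\frac{C\epsilon_\ell}{d-\ell}.$$
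Thus $J_{\ell+1}-J_\ell\le C+C\sqrt{J_\ell/(d-\ell)}$, with $J_0=0$. Summing, $J=\max_\ell J_\ell$ satisfies $J\le Cd+2C\sqrt{dJ}$, so $J=O(d)$.

Therefore $W_2(X+\xi,Z+\xi)\le C\sqrt d$. Removing $\xi$ from both sides costs at most $2\sqrt d$ by the triangle inequality. ∎

## 6. Proofs of Theorems 2 and 3(a)

Let $L$ be a large absolute constant, chosen at the end of the next proof, and put $a=L^2$. Within that proof, $C$ and $c$ do not depend on $L$. For $A\succ0$, define
$$\Phi(A)=\tfrac12\log\det(2\pi A)-La\operatorname{tr}(A+aI)^{-1}.$$
This function is increasing in the positive semidefinite order. Let $\mathcal H(X)$ denote either $H(X)-d/2$ or $-\log\max_x\mathbb P(X=x)$.

**Proposition 8.** For every diagonal $D\succeq0$ with $\Sigma+D\succ0$,
$$\mathcal H(X)\ge\Phi(\Sigma+D)-\operatorname{tr}D/a.$$

The matrix $D$ lets the induction continue when a conditional covariance is degenerate.

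*Proof.* We use induction on $d$, the case $d=0$ being trivial. Put $A=\Sigma+D$. By (9), we can choose $i$ with $\operatorname{tr}(A^{-1}M_i)\le2$. Use the notation of Section 4, deleting the zero row and column $i$.

Let $A^\circ$ be the Schur complement of $A_{ii}$ in $A$. Its inverse is a principal submatrix of $A^{-1}$, so (10) gives
$$V\operatorname{tr}\big((A^\circ)^{-1}B\big)\le2.\tag{15}$$
Let $\delta=D_{ii}$, and let $D',b'$ be $D,b$ with coordinate $i$ removed. Then
$$A^\circ=\Sigma^\circ+D'+\frac{V\delta}{V+\delta}b'b'^{\mathsf T}\preceq\Sigma^\circ+D^\circ$$
for a diagonal $D^\circ\succeq0$ with $\operatorname{tr}D^\circ\le\operatorname{tr}D-\delta^2/(V+\delta)$.

Set $\Theta=\Phi(A^\circ)-\operatorname{tr}D^\circ/a$ and $W=\max(V,a)$. Let $X^k$ be the remaining $d-1$ coordinates conditioned on $S=k$. Induction and monotonicity of $\Phi$ give, for any symmetric $F$ with $A^\circ+F\succ0$,
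$$\mathcal H(X^k)\ge\Theta+\Phi(A^\circ+F)-\Phi(A^\circ)-\|F-\Delta_k\|_\diamond/a.\tag{16}$$

*Step 1: a deterministic gain.* We claim that
$$\Phi(A)-\operatorname{tr}D/a\le\Theta+\tfrac12\log(2\pi W)-\frac{\sqrt L\,a}{4W}.\tag{17}$$
Let $\lambda$ be a random eigenvalue of $A$, with law defined by $\mathbb E\psi(\lambda)=(A\psi(A))_{ii}/A_{ii}$. Diagonal dominance gives $\mathbb E\lambda\le2A_{ii}$. The matrix determinant lemma gives, for all $s>0$,
$$\det(A^\circ+sI)=\det(A+sI)\,\mathbb E(\lambda+s)^{-1}.$$
Take logarithmic derivatives at $s=a$ and apply Jensen's inequality twice:
$$\operatorname{tr}(A+aI)^{-1}-\operatorname{tr}(A^\circ+aI)^{-1}=\frac{\mathbb E(\lambda+a)^{-2}}{\mathbb E(\lambda+a)^{-1}}\ge\frac1{2(V+\delta)+a}.$$
Since $\det A=(V+\delta)\det A^\circ$, it remains to show
$$\frac{La}{2(V+\delta)+a}+\frac{\delta^2}{a(V+\delta)}-\frac12\log\frac{V+\delta}W\ \ge\ \frac{\sqrt L\,a}{4W}.$$

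- If $\delta\le W$, the left side is at least $\frac{La}{5W}+\frac{\delta^2}{2aW}-\frac\delta{2W}\ge(\frac L5-\frac18)\frac aW$.
- If $\delta>W$, it is at least $\frac{La}{5\delta}+\frac\delta{2a}-\frac\delta{ea}\ge\sqrt{L/10}$.

Both bounds suffice for $L\ge4$. This proves (17).

*Step 2: the case $V<a$.* Take $F=0$ in (16). By Lemma 7(a), $\mathcal H(X^k)\ge\Theta-2-|y|/a$. We have $\mathbb E|S-m|\le\sqrt a$, and (2) gives $-\log\mathbb P(S=k)\ge|y|/a-C$. So for both meanings of $\mathcal H$,
$$\mathcal H(X)\ge\Theta-C.\tag{18}$$

*Step 3: the case $V\ge a$.* We show that
$$\mathcal H(X)\ge\Theta+\tfrac12\log(2\pi V)-CL^2/V.\tag{19}$$
Suppose $\pm F\preceq sB$ with $s\le V/4$. By (1) and (15), $\|(A^\circ)^{-1/2}F(A^\circ)^{-1/2}\|_1\le2s/V\le\frac12$. The same holds with $A^\circ+aI$ in place of $A^\circ$. Expanding the logarithm and the resolvent gives
$$\Phi(A^\circ+F)-\Phi(A^\circ)\ge\operatorname{tr}(\Gamma F)-CLs^2/V^2,\tag{20}$$
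where $\Gamma=\frac12(A^\circ)^{-1}+La(A^\circ+aI)^{-2}$. Since $0\preceq\Gamma\preceq L(A^\circ)^{-1}$, we have $\operatorname{tr}(\Gamma B)\le2L/V$.

Call $k$ *good* if $|y|\le c_0V$, where $c_0$ is a small absolute constant.

*Point probabilities.* For good $k$, take $F=\Delta_k$. By (6), (16), (20) and Lemma 7(c),
$$-\log\mathbb P(S=k)+\mathcal H(X^k)\ge\Theta+\tfrac12\log(2\pi V)+\frac{y^2}{4V}-\frac{CL(1+|y|)}V.$$
The last two terms sum to at least $-CL^2/V$.

For other $k$, take $F=0$. By (2) and Lemma 7(a), the left side is at least $\Theta+(c-C/a)|y|-\log2$. For large $a$, this exceeds $\Theta+\frac12\log(2\pi V)$. Minimizing over $k$ proves (19) for point probabilities.

*Entropy.* Put $\bar F=\mathbb E[\Delta_S+r_Sr_S^{\mathsf T}\mid S\text{ good}]$. The unconditional expectation of this matrix is zero, so Lemma 7(a) and (2) give $\|\bar F\|_\diamond\le C/V$.

For good $k$, take $F=F_k:=\Delta_k-\bar F$. Lemma 7(c) gives
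$$\pm F_k\preceq C(\sqrt V+|y|)B,\qquad\mathbb E[F_S\mid\text{good}]=-\mathbb E[r_Sr_S^{\mathsf T}\mid\text{good}]\succeq-CB.$$
For other $k$, take $F=0$. By Lemma 7(a) and (2), these values cost at most $C/V$ in expectation.

Averaging (16) and (20) gives $\sum_k\mathbb P(S=k)\mathcal H(X^k)\ge\Theta-CL/V$. The chain rule and the entropy bound of Lemma 5 now give (19).

*Conclusion.* In both (18) and (19),
$$\mathcal H(X)\ge\Theta+\tfrac12\log(2\pi W)-C(\log L)\,a/W.$$
For large $L$, comparison with (17) closes the induction. ∎

Taking $D=0$ in Proposition 8 proves Theorem 3(a). It also gives
$$H(X)\ge\tfrac12\log\det(2\pi e\Sigma)-C\operatorname{tr}\Sigma^{-1}.$$
If $U$ is independent and uniform on $[-\frac12,\frac12]^d$, then
$$D_{\rm KL}(X+U\,\|\,Z)=\tfrac12\log\det(2\pi e\Sigma)+\tfrac1{24}\operatorname{tr}\Sigma^{-1}-H(X)\le C\operatorname{tr}\Sigma^{-1}.$$
Rounding does not increase relative entropy. Together with Pinsker's inequality, this proves Theorem 2. ∎

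## 7. Proof of Theorem 3(b)

We first prove a lower bound under some tilt. We then show that the cost of the tilt pays for its effect on the covariance.

**Lemma 9.** Let $x$ be in the support of $X$. There are $\theta\in\mathbb R^d$ and diagonal matrices $D_1,\dots,D_d\succeq0$ such that $D_j$ is supported on the coordinates $\ge j$, $\operatorname{tr}D_j\le C$, and
$$\mathbb P_\theta(X=x)\ge\det\Big(2\pi\Big(\Sigma_\theta+\sum_jD_j\Big)\Big)^{-1/2}.$$

*Proof.* Apply induction to $(X_2,\dots,X_d)$ given $X_1=x_1$. This yields $\theta_2,\dots,\theta_d$ and $D_2,\dots,D_d$. The choice of $\theta_1$ does not affect that conditional law.

If $x_1$ is not an extreme value of $X_1$, choose $\theta_1$ so that $\mathbb E_\theta X_1=x_1$. Otherwise choose it so that $\mathbb E_\theta(X_1-x_1)^2\le\frac12$. Use the notation of Section 4 for $\mathbb P_\theta$ and $i=1$. In either case,
$$\mathbb P_\theta(X_1=x_1)\ge(2\pi(V+C))^{-1/2},\qquad\|\Delta_{x_1}\|_\diamond\le C.$$
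For $V\ge V_0$, these follow from (6), Lemma 7(c) and (10). For $V<V_0$, use Lemma 7(a), Chebyshev's inequality, and the fact that an integer mean of a Bernoulli sum is its mode [D].

Choose a diagonal $D'\succeq\pm\Delta_{x_1}$ on the coordinates $\ge2$ with $\operatorname{tr}D'\le C$, and put $D_1=Ce_1e_1^{\mathsf T}+D'$. The $(1,1)$ entry of $\Sigma_\theta+\sum_jD_j$ is $V+C$. Its Schur complement is at least
$$\Sigma^\circ+D'+\sum_{j\ge2}D_j\ \succeq\ \operatorname{Cov}_\theta\big((X_2,\dots,X_d)\mid X_1=x_1\big)+\sum_{j\ge2}D_j.$$
Multiplying the two probability bounds completes the induction. ∎

**Lemma 10.** Let $G=(\Sigma+20I)^{-1}$ and $K(\theta)=\log\mathbb Ee^{\theta\cdot(X-\mu)}\ge0$. For every $\theta\in\mathbb R^d$,
$$\tfrac12\operatorname{tr}\big(G(\Sigma_\theta-\Sigma)\big)-K(\theta)\le2\operatorname{tr}G.$$

*Proof.* We may assume $X$ is not constant. Let $h$ maximize the left side over the segment $[0,\theta]$. If $h=0$ we are done. Otherwise, for $t\in[0,1]$ put
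$$\Lambda(t)=\operatorname{tr}(G\Sigma_{th}),\quad u(t)=\sqrt{\operatorname{tr}(G\Sigma_{th}G)},\quad Q(t)=\Sigma_{th}[h],\quad\mathcal E=\int_0^1Q.$$
Maximality gives $2\mathcal E\le\Lambda'(1)$. Since $u(0)^2\le\operatorname{tr}G$, it suffices to prove $\Lambda(1)-\Lambda(0)\le4u(0)^2$.

For any fixed symmetric $F$, (7) and (9) give
$$\Big|\frac d{dt}\operatorname{tr}(F\Sigma_{th})\Big|=\Big|\sum_{i=1}^d\kappa(e_i,Fe_i,h)\Big|\le\sqrt{2Q\operatorname{tr}(F\Sigma_{th}F)}.$$
Here and below, $\kappa$, $w_{ij}$ and $M_i$ refer to $\mathbb P_{th}$. Taking $F=G$ and $F=G^2$ yields
$$|\Lambda'|\le u\sqrt{2Q},\qquad u(t)\le u(0)+\sqrt{\mathcal E}/20.\tag{21}$$

Define $\omega(s)=\min(|s|,s^2)$ and
$$\Omega_i(t)=\sum_{j\ne i}w_{ij}\,\omega(h_j-h_i),\qquad\Omega=\sum_{i=1}^d\Omega_i,$$
where $j$ ranges over $\{0,\dots,d\}$. Then $\Omega\le2Q$. With $o_j=\omega(h_j-h_i)$, inequality (7) gives $|\Omega_i'|=|\kappa(e_i,o,h)|\le M_i[h]$. So $|\Omega'|\le2Q$, and
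$$\Omega(1)\le\int_0^1(\Omega+|\Omega'|)\le4\mathcal E.\tag{22}$$

Now work at $t=1$, where $\Lambda'(1)=\sum_{i,l=1}^dG_{il}\,\kappa(e_i,e_l,h)$. Fix $i,l$, and replace $h$ by $y=h-h_i\mathbf 1\in\mathbb R^{d+1}$. Split $y=y^1+y^2+y^3$ by restricting it to three sets of coordinates $j$.

1. *Coordinates with $|y_j|\le1$.* This part does not depend on $l$, and $M_i[y^1]\le\Omega_i$. Its total contribution is at most $\sum_i\sqrt{M_i[Ge_i]\,\Omega_i}\le u\sqrt\Omega$.

2. *Coordinates with $1<|y_j|\le2|y_l|$.* If there are any, then $|y_l|>\frac12$, so $l\ne i$ and $w_{il}|y_l|\le2\Omega_i$. Also $M_i[y^2]\le2|y_l|\Omega_i$ and $M_i[e_l]=w_{il}$. Thus $|\kappa(e_i,e_l,y^2)|\le2\Omega_i$.

3. *Coordinates with $|y_j|>\max(1,2|y_l|)$.* Here $j\ne i,l$, and $|y_j|=\omega(h_j-h_i)\le4\omega(h_j-h_l)$. Applying (7) at $j$ gives $|\kappa(e_j,e_i,e_l)|\le(w_{ij}+w_{lj})/2$. Thus $|\kappa(e_i,e_l,y^3)|\le\frac12\Omega_i+2\Omega_l$.

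The matrix $\Sigma+20I$ has nonpositive off-diagonal entries and row sums at least $20$. So $G$ has nonnegative entries and row sums at most $1/20$. Using (21) and (22),
$$2\mathcal E\le\Lambda'(1)\le u(1)\sqrt{\Omega(1)}+\tfrac{9}{40}\Omega(1)\le2u(0)\sqrt{\mathcal E}+\mathcal E.$$
Hence $\sqrt{\mathcal E}\le2u(0)$. By (21) again, $\Lambda(1)-\Lambda(0)\le1.1\,u(0)\sqrt{2\mathcal E}\le4u(0)^2$. ∎

*Proof of Theorem 3(b).* By (F2), $\mu$ is in the support. Order the coordinates so that $G_{11}\ge\dots\ge G_{dd}$, and apply Lemma 9 with $x=\mu$. The ordering ensures that $D=\sum_jD_j$ satisfies $\operatorname{tr}(GD)\le C\operatorname{tr}G$.

By concavity of $\log\det$ and Lemma 10,
$$\begin{aligned}\tfrac12\log\det(\Sigma_\theta+D)&\le\tfrac12\log\det(\Sigma+20I)+\tfrac12\operatorname{tr}\big(G(\Sigma_\theta-\Sigma+D)\big)\\&\le\tfrac12\log\det(\Sigma+20I)+K(\theta)+C\operatorname{tr}G.\end{aligned}$$
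Since $\mathbb P(X=\mu)=e^{K(\theta)}\mathbb P_\theta(X=\mu)$, we obtain
$$\mathbb P(X=\mu)\ge\det\big(2\pi(\Sigma+20I)\big)^{-1/2}e^{-C\operatorname{tr}G}.$$
Finally, $(\lambda+20)e^{2C/(\lambda+20)}\le\lambda+C'$ for all $\lambda\ge0$. Applying this to each eigenvalue of $\Sigma$ finishes the proof. ∎

## 8. Sharpness

**Theorem 1.** If all $\Sigma_{jj}\ge1$, every coupling satisfies
$$\mathbb E|X-Z|^2\ge\sum_j\mathbb E\operatorname{dist}(Z_j,\mathbb Z)^2\ge cd.$$

**Theorem 2.** Take independent $X_j\sim\operatorname{Bin}(4m_j,\frac14)$, for arbitrary integers $m_j\ge C$. This vector is Poisson multinomial, with variances $\lambda_j=3m_j/4$.

Let $\psi_j(x)=\sin((x_j-m_j)/\sqrt{\lambda_j})$ and $\eta_j=\mathbb E\psi_j(X)$. By (5), $|\eta_j|\asymp\lambda_j^{-1/2}$. Put $\beta=\min(1,|\eta|)$ and $c_j=\beta\eta_j/|\eta|^2$. Then $\sum c_j^2\le1$ and $\sum c_j\eta_j=\beta$.

The function $\prod_j(1+\mathrm ic_j\psi_j)$ has modulus at most $\sqrt e$. By symmetry, its mean under $[Z]$ is $1$. Its mean under $X$ has modulus at least $1$ and argument in $[\pi\beta/4,\beta]$. Hence
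$$d_{\rm TV}(X,[Z])\ge c\min\big(1,\sqrt{\operatorname{tr}\Sigma^{-1}}\big).$$
By Pinsker's inequality, the relative entropy bound is also sharp when $\operatorname{tr}\Sigma^{-1}\le1$.

**Theorem 3.** In the same example, Stirling's formula gives
$$-\log\Big(\mathbb P(X=\mu)\sqrt{\det(2\pi\Sigma)}\Big)\asymp\operatorname{tr}\Sigma^{-1}.$$

## 9. Proof of Corollary 4

Orient the edges independently and uniformly, and let $X$ be the vector of out-degrees. Its generating polynomial $\prod_{uv\in E}(z_u+z_v)/2$ is stable, and $\mathrm{EO}=2^{|E|}\,\mathbb P(X=\mu)$.

Let $\mathcal D=\operatorname{diag}(d_v)$, and let $\mathcal N$ be the normalized adjacency matrix, with eigenvalues $x_j\in[-1,1]$. Then $4\Sigma=\mathcal D^{1/2}(I-\mathcal N)\mathcal D^{1/2}$. Put $\eta=\sum_v1/d_v$. Because the graph is simple,
$$\operatorname{tr}\mathcal N=0,\qquad\operatorname{tr}\mathcal N^2=\sum_{uv\in E}\frac2{d_ud_v}\le\eta.$$

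Let $\Pi$ be the spectral projection of $\mathcal N$ onto the eigenvalues above $\frac12$. Then $\Pi\preceq4\mathcal N^2$, so $\operatorname{rank}\Pi\le4\eta$. Since $I-\mathcal N+\Pi\succeq I/2$, eigenvalue interlacing gives
$$\operatorname{tr}(I+\Sigma)^{-1}\le\operatorname{rank}\Pi+\operatorname{tr}(I+\mathcal D/8)^{-1}\le12\eta.$$

Expand $\det(I-\mathcal N+\mathcal D^{-2})$ in principal minors of $\mathcal D^{-2}$, in an eigenbasis of $\mathcal N$. All terms are nonnegative. Keep the term corresponding to the range of $\Pi$, and apply Jensen's inequality to that minor:
$$\log\det(I-\mathcal N+\mathcal D^{-2})\ge\sum_{x_j\le1/2}\log(1-x_j)-2\sum_v\Pi_{vv}\log d_v.$$
The first sum is at least $-\eta$, because $\log(1-x)\ge-x-x^2$ on $[-1,\frac12]$ and $\sum_{x_j\le1/2}x_j\le0$. For the second, charge each edge to an endpoint of smaller degree:
$$\sum_v\Pi_{vv}\log d_v\le4\sum_{uv\in E}\frac{\log(d_ud_v)}{d_ud_v}\le8\sum_v\frac{\log d_v}{d_v}.$$

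Proposition 8 with $D=\mathcal D^{-1}/4$ now yields
$$\mathbb P(X=\mu)\le\prod_v(\pi d_v/2)^{-1/2}\cdot\exp\Big(C\sum_v\frac{\log d_v}{d_v}\Big).$$
Since $2^{-d_v}\binom{d_v}{d_v/2}=(\pi d_v/2)^{-1/2}e^{O(1/d_v)}$, the upper bound follows. ∎

By concavity, the error per vertex is $O(\log d_{\rm hm}/d_{\rm hm})$, where $d_{\rm hm}$ is the harmonic mean degree. Complete graphs attain this order [IMZ2, §2].
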